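\documentclass[reqno]{amsart}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\vep}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\meas}{\operatorname{meas}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title{A bilinear proof of paucity for sums of $k$-th powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all large $k$ and all $s\le \sqrt{k}/17$, we prove that the number of integers up to $N$ that are sums of $s$ positive $k$-th powers has order $N^{s/k}$. This was known for $s$ up to a multiple of $\log k/\log\log k$. The result comes from an asymptotic formula, with a power saving, for the $2s$-th moment of a smooth Weyl sum. The proof is a bilinear congruencing argument in which H\"older's inequality is replaced by a reflection inequality that keeps the diagonal solutions out.
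\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $k\ge 3$. For $P\ge 1$ and $R\ge 2$, let $\A(P,R)$ be the set of positive integers up to $P$ with no prime factor larger than $R$, and put
\[
f(\alpha;P,R):=\sum_{x\in\A(P,R)}e(\alpha x^k),\qquad S_s(P,R):=\int_0^1|f(\alpha;P,R)|^{2s}\,d\alpha,
\]
where $e(z):=e^{2\pi iz}$. By orthogonality, $S_s(P,R)$ counts the solutions of
\begin{equation}\label{eqn}
x_1^k+\dots+x_s^k=y_1^k+\dots+y_s^k
\end{equation}
with all variables in $\A(P,R)$. A solution is \emph{diagonal} if $(x_1,\dots,x_s)$ is a permutation of $(y_1,\dots,y_s)$. Let $N_s(P,R)$ be the number of the remaining solutions. The main result of this paper says that they are rare.

\begin{thm}\label{main}
Let $k\ge k_0:=15^{32}$ and $1\le s\le \sqrt{k}/17$. There exist $\eta,\delta>0$, depending only on $k$, such that $N_s(P,R)\lsm P^{s-\delta}$ whenever $2\le R\le P^\eta$. Consequently
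\begin{equation}\label{asymp}
S_s(P,R)=s!\,|\A(P,R)|^s+O(P^{s-\delta}).
\end{equation}
\end{thm}

Let $\nu_{s,k}(N)$ be the number of integers up to $N$ that are sums of $s$ positive $k$-th powers. Clearly $\nu_{s,k}(N)\le N^{s/k}$, and Erd\H{o}s and Graham \cite{EG80} asked whether this is the true order of magnitude for all $s<k$. Take $P=(N/s)^{1/k}$ and $R=P^\eta$. Dickman's theorem gives $|\A(P,R)|\gtrsim P$, and the Cauchy--Schwarz inequality gives $\nu_{s,k}(N)\ge |\A(P,R)|^{2s}/S_s(P,R)$. So Theorem \ref{main} has the following consequence.

\begin{coro}\label{count}
If $k\ge k_0$ and $1\le s\le\sqrt{k}/17$, then $N^{s/k}\lsm\nu_{s,k}(N)\le N^{s/k}$ for all large $N$.
\end{coro}

For $s=2$ the order of $\nu_{s,k}(N)$ was found by Erd\H{o}s and Mahler \cite{EM38}. For larger $s$ it has been found by the determinant method, which shows that almost all solutions of \eqref{eqn} in $[1,P]$ are diagonal. Browning and Heath-Brown \cite{BHB04} did this for $s=3$ and $k\ge33$, and Salberger and Wooley \cite{SW10} for every $s$ and $k\ge(2s-1)^{4s}$. The last condition restricts $s$ to $O(\log k/\log\log k)$. Beyond that range one has the iterative method of Vaughan \cite{Vau89}. With it Wooley \cite{Woo95} proved the ``quasi-diagonal'' bound $S_s(P,P^\eta)\lsm P^{s+\theta}$ for $s$ up to a small multiple of $\sqrt k$, where $\theta$ is positive but exponentially small in $k/s^2$. Theorem \ref{main} replaces this power loss by an asymptotic formula with a power saving. At the other end of the range of $s$, Chow and Dietmann \cite{CD26} have recently shown that $O(k)$ powers represent every large integer.

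Theorem \ref{main} combines two statements. We say that \emph{square-root cancellation holds at order $r$} if for every $\vep>0$ there is $\eta>0$ such that
\begin{equation}\label{sqrt}
S_r(P,R)\lsm P^{r+\vep}\qquad\text{whenever } 2\le R\le P^\eta .
\end{equation}
By H\"older's inequality it then holds at all lower orders.

\begin{thm}\label{cancel}
If $k\ge 80$ and $4r(r+1)\le k$, then square-root cancellation holds at order $r$.
\end{thm}

\begin{thm}\label{transfer}
Let $k\ge k_0$ and $1\le s\le k/512$. If square-root cancellation holds at order $8s$, then the conclusions of Theorem \ref{main} hold for $k$ and $s$.
\end{thm}

If $k\ge k_0$ and $289s^2\le k$, then $32s(8s+1)\le k$ and $512s\le k$. So these two theorems imply Theorem \ref{main}. Theorem \ref{transfer} also shows that Hypothesis K$^*$ of Hardy and Littlewood \cite{HL25}, the conjecture that $S_k(P,P)\lsm P^{k+\vep}$, would answer the question of Erd\H{o}s and Graham for $k\ge k_0$ and all $s\le k/512$. We do not reach the full range $s<k$. Our method also needs the variables to be smooth, so it gives no asymptotic formula for $\nu_{s,k}(N)$ itself.

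The model for the proof is the bilinear argument of Guo, Li and Yung \cite{GLY21} for the cubic moment curve, which is in turn modelled on efficient congruencing \cite{Woo16}. There one localizes most of the variables to a single short arc, and applies $L^2$ orthogonality to the few that remain. Decoupling and efficient congruencing give the analogue of \eqref{sqrt} for Vinogradov's system in the optimal range \cite{Woo16,BDG16}. However, the localization is done by H\"older's inequality. This inserts absolute values, and so brings back the diagonal solutions even if they were removed at the start. An argument of this kind therefore cannot give a bound below $P^s$.

Our substitute for H\"older's inequality is Lemma \ref{reflect}. We single out one variable $y$ and split the others into two groups $A$ and $B$. If there are many solutions in which $y$ is not cancelled by another variable, then the same holds for the equation formed from $y$, $A$ and their mirror image, or else for the one formed from $y$, $B$ and their mirror image. We cannot always decide which, but we can arrange that either outcome is useful. After $O(\log s)$ reflections, all but fewer than $s$ of the variables are divisible by one integer $q$. The congruence modulo $q^k$ then saves more than the localization has cost.

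Iterated reflections of this kind are related to the Cauchy--Schwarz trees of Conlon and Lee \cite{CL17}. The two-sided alternative in Lemma \ref{reflect} is similar in spirit to Host's argument on pairwise independent joinings \cite{Hos91}. The proof of Theorem \ref{cancel} uses the same ingredients as \cite{Vau89,Woo95}, and the gain comes from applying them to one level set at a time. We use the theorem of Salberger and Wooley for $s\le 8$ to start an induction, and this is the only source of the constant $k_0$.

\bigskip

{\bf Organization of paper.} Section \ref{properties} defines the counting functions, states five lemmas and proves the first three. Lemma \ref{tail} and Theorem \ref{cancel} are proved in Section \ref{sec:tail}, and Lemma \ref{reflect} in Section \ref{sec:reflect}. Section \ref{sec:iter} contains the iteration that gives Theorem \ref{transfer}.

\bigskip

{\bf Notation.} We write $X\lsm Y$, $Y\gtrsim X$ or $X=O(Y)$ if $|X|\le CY$, where $C$ may depend on $k$ and on small parameters such as $\vep$ and $\eta$. It never depends on $P$, $R$ or any modulus. All the numbers of variables that occur are bounded in terms of $k$. We abbreviate $\A=\A(P,R)$, $S_r=S_r(P,R)$ and $N_r=N_r(P,R)$, and we put $S_0:=1$. Lebesgue measure on $\mathbb{R}/\Z$ is denoted by $\meas$.

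\section{Main quantities and their properties}\label{properties}

Fix a set $\Y\subset\A$. A \emph{system} $\sigma$ consists of a finite index set $I$ together with a sign $c_i\in\{1,-1\}$ and a positive integer $d_i$ for each $i\in I$. Let $\M(\sigma)$ be the number of solutions of
\begin{equation}\label{system}
y^k+\sum_{i\in I}c_ix_i^k=0
\end{equation}
such that $y\in\Y$, $x_i\in\A$ and $d_i\mid x_i$ for all $i$, and
\begin{equation}\label{nocancel}
y\ne x_i\qquad\text{whenever } c_i=-1 .
\end{equation}
We compare this count with the square root of the number of tuples by setting
\[
\rho(\sigma):=P^{-(|I|+1)/2}\M(\sigma).
\]

For $A\subset I$, the \emph{reflection} $\sigma^A$ is the system belonging to the equation
\begin{equation}\label{mirror}
y^k+\sum_{i\in A}c_ix_i^k=(y')^k+\sum_{i\in A}c_i(x_i')^k .
\end{equation}
Thus $\sigma^A$ has $2|A|+1$ indices. They carry the data $(c_i,d_i)$ and $(-c_i,d_i)$ for each $i\in A$, and $(-1,1)$ for the variable $y'$. When all terms of \eqref{mirror} are moved to the left, there are $|A|+1$ of each sign. So \eqref{mirror} is an instance of \eqref{eqn}, and a solution satisfying \eqref{nocancel} is not diagonal. Hence
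\begin{equation}\label{small}
\M(\sigma^A)\le N_{|A|+1}.
\end{equation}

Two representation functions will be used. For $w\in\Z$, let $r_A(w)$ be the number of tuples $(x_i)_{i\in A}$ with $x_i\in\A$, $d_i\mid x_i$ and $\sum_{i\in A}c_ix_i^k=w$. Then
\begin{equation}\label{energy}
\sum_w r_A(w)^2\le S_{|A|}.
\end{equation}
For $y\in\Y$ and $z\in\Z$, let $r_A(z;y)$ be the number of tuples counted by $r_A(-z-y^k)$ that satisfy \eqref{nocancel} for $i\in A$.

\begin{lemma}\label{arith}
Let $\vep>0$.
\begin{enumerate}[\rm(i)]
\item For $z\neq0$ and $c=\pm1$, the equation $y^k+cx^k=z$ has $O(P^\vep)$ solutions with $1\le x,y\le P$.
\item For $q\ge1$ and $z\in\Z$, there are $O(q^\vep)$ classes $\xi$ modulo $q^k$ with $(\xi,q)=1$ and $\xi^k\equiv z \pmod{q^k}$.
\item For $1\le y\le P$, there are $O(P^\vep)$ positive integers up to $P$ all of whose prime factors divide $y$.
\end{enumerate}
\end{lemma}

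\begin{proof}
If $c=-1$ or $k$ is odd, then $y+cx$ divides $z$, and each value of $y+cx$ gives at most $k$ solutions. Otherwise $z$ is being written as a sum of two squares. In both cases (i) follows from the divisor bound. The unit group modulo a prime power has at most $2k$ elements of order dividing $k$, which gives (ii). The count in (iii) is at most $P^{\vep/2}\prod_{p\mid y}(1-p^{-\vep/2})^{-1}\lsm P^\vep$.
\end{proof}

The next lemma localizes sixteen variables, each with its own modulus. It does so without inserting absolute values.

\begin{lemma}[Bilinear reduction, cf. Lemma 2.3 of \cite{GLY21}]\label{reduction}
Let $s\ge9$, $1\le M\le P$ and $\vep>0$. There are integers $q_1,\dots,q_{16}\in(M,MR]$ and a system $\sigma$ with $I=\{1,\dots,2s-1\}$, with $d_i=q_i$ for $i\le16$ and $d_i=1$ for $i>16$, such that
\[
N_s\lsm PN_{s-1}+P^\vep(PMS_{2s-2})^{1/2}+(MR)^{16}\M(\sigma).
\]
Here $\Y$ is the set of $y\in\A$ coprime to $q_1\cdots q_{16}$.
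\end{lemma}

\begin{proof}
At most $s^2PN_{s-1}$ non-diagonal solutions of \eqref{eqn} have a variable on the left equal to a variable on the right. For the others, call the first variable $y$ and the rest $x_1,\dots,x_{2s-1}$. They then satisfy \eqref{system} and \eqref{nocancel} for a fixed choice of signs.

Call a pair $(y,x)$ degenerate if the largest divisor of $x$ coprime to $y$ is at most $M$. By Lemma \ref{arith}(iii), there are $O(P^{1+\vep}M)$ degenerate pairs. Fix $i\le 16$, and let $m(z)$ count the degenerate pairs $(y,x_i)$ that satisfy \eqref{nocancel} and $y^k+c_ix_i^k=z$. Then $m(0)=0$, so Lemma \ref{arith}(i) gives $\sum_z m(z)^2\lsm P^{1+2\vep}M$. By Cauchy--Schwarz and \eqref{energy}, the number of solutions with $(y,x_i)$ degenerate is $O(P^\vep(PMS_{2s-2})^{1/2})$.

In each remaining solution and for each $i\le16$, the part of $x_i$ coprime to $y$ exceeds $M$ and has all its prime factors at most $R$. So it has a divisor $q_i\in(M,MR]$. We choose the tuple $(q_1,\dots,q_{16})$ that occurs most often.
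\end{proof}

\begin{lemma}[Congruencing, cf. Lemma 3.1 of \cite{GLY21}]\label{congr}
Let $\sigma$ be a system with $I=A\sqcup B$. Suppose that $d_i=q$ for all $i\in B$, and that every $y\in\Y$ is coprime to $q\le P$. Put $t=|A|+1$. Then for every $\vep>0$,
\[
\M(\sigma)^2\lsm S_{|B|}\big(N_t+P^{t+\vep}(q^{-k}+P^{-1})\big).
\]
\end{lemma}

\begin{proof}
The function $r_B$ is supported on multiples of $q^k$. By Cauchy--Schwarz and \eqref{energy},
\[
\M(\sigma)^2\le\Big(\sum_{q^k\mid z}r_B(z)\sum_{y\in\Y}r_A(z;y)\Big)^2\le S_{|B|}\sum_{q^k\mid z}\Big(\sum_{y\in\Y}r_A(z;y)\Big)^2 .
\]
The last sum counts solutions of \eqref{mirror} in which both sides are divisible by $q^k$, $y\in\Y$, and \eqref{nocancel} holds for the variables $x_i$ with $i\in A$. At most $N_t$ of these are non-diagonal.

To count the diagonal ones, move all terms to the left. Fix one of the $t!$ ways of matching the variables of sign $+1$ with equal variables of sign $-1$. A solution is then determined by $y$ and the other $t-1$ variables of sign $+1$. By \eqref{nocancel}, the partner of $y$ is not one of the $x_i$. So those other $t-1$ variables already determine every $x_i$ with $i\in A$. Finally $y^k\equiv-\sum_{i\in A}c_ix_i^k\pmod{q^k}$, which by Lemma \ref{arith}(ii) leaves $O(P^\vep(Pq^{-k}+1))$ choices for $y$.
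\end{proof}

The last two lemmas carry the main ideas.

\begin{lemma}[Large values]\label{tail}
Let $p\ge8$ be an integer with $p(p+2)\le k$, and let $0<\vep<1$. There is $E=E(k,\vep)$ such that for all $P\ge1$, $R\ge2$ and $V>0$,
\[
\meas\{\alpha:|f(\alpha;P,R)|\ge V\}\lsm R^{E}P^{p/2+\vep}V^{-p}.
\]
\end{lemma}

\begin{lemma}[Reflection]\label{reflect}
Let $\sigma$ be a system with $I=A\sqcup B$. Then
\[
\M(\sigma)\le(|I|+1)\big(S_{|A|}S_{|B|}\big)^{1/2}+\big(\M(\sigma^A)S_{|B|}\big)^{1/2}+\big(\M(\sigma^B)S_{|A|}\big)^{1/2}.
\]
\end{lemma}

In particular, if \eqref{sqrt} holds for $r=|A|$ and $r=|B|$, then
\begin{equation}\label{rho}
\rho(\sigma)\lsm P^\vep\big(P^{-1/2}+\rho(\sigma^A)^{1/2}+\rho(\sigma^B)^{1/2}\big).
\end{equation}
So a power saving for both reflections gives a power saving for $\sigma$.

\section{Square-root cancellation}\label{sec:tail}

First we deduce Theorem \ref{cancel} from Lemma \ref{tail}. Since $k\ge 80$, we may assume that $r\ge4$. Take $p=2r$ and sum over dyadic $V\in[1,P]$. This gives $S_r\lsm R^EP^{r+\vep}\log(2P)$, which is $O(P^{r+3\vep})$ when $R\le P^{\vep/E}$.

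The idea of the proof of Lemma \ref{tail} is as follows. Suppose that $|f|$ exceeds $P^{1/2}$ by a factor $W$. Passing to the multiples of an integer $q$ costs about $q^{p/2+1}$, and orthogonality modulo $q^k$ gains $W^{-2}$ outside an exceptional set of measure about $q^{-k}$. We take $q$ just large enough for the exceptional set to be negligible at this level. The cost is then a small power of $W$, however small $W$ may be.

\begin{proof}[Proof of Lemma \ref{tail}]
Fix $R_0\ge2$. Let $T$ be the least number such that
\begin{equation}\label{Tdef}
\meas\{\alpha:|f(\alpha;P,R)|\ge V\}\le T\,P^{p/2+\vep}V^{-p}
\end{equation}
for all $P\ge1$, $2\le R\le R_0$ and $V>0$. It is finite, because $|\A(P,R)|\le(1+\log_2P)^{R_0}$. No implied constant below depends on $T$ or $R_0$. Fix $P,R,V$, write $f=f(\cdot\,;P,R)$, and put
\[
\tau:=\frac{\vep}{4kp},\qquad W:=VP^{-1/2},\qquad \mu:=P^{p/2+\vep}V^{-p}=P^\vep W^{-p}.
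\]
We will show that
\begin{equation}\label{goal}
\meas\{|f|\ge V\}\le\big(T/2+O(R_0^{p/(2\tau)})\big)\mu .
\end{equation}
This gives $T\lsm R_0^{p/(2\tau)}$, which proves the lemma.

Let $C$ be large in terms of $k$ and $\vep$. The set in \eqref{goal} is empty unless $V\le P$, and in that case $\mu\ge P^{-p/2}$. So \eqref{goal} holds if $P\le CR_0^{1/\tau}$. It also holds if $W\le P^{\vep/p}$, since then $\mu\ge1$. From now on we may assume that
\begin{equation}\label{assume}
P\ge C,\qquad R\le P^\tau,\qquad W>P^{\vep/p}.
\end{equation}
Put $M:=\min(P,W^{2p})^{1/k}$ and $G:=P^\tau$. Note that $M>1$ and $MR\le P$.

\smallskip
\emph{Step 1: factorization.}
Let $\pi(q)$ be the least prime factor of $q$. Let $\mathcal{Q}$ be the set of $q\in\A(MR,R)$ with $M<q\le M\pi(q)$. As in \cite{Vau89}, list the prime factors of $x$ in decreasing order and stop when their product first exceeds $M$. This shows that each $x\in\A$ with $x>M$ has a unique factorization $x=qv$ with $q\in\mathcal{Q}$ and $v\in\A(P/q,\pi(q))$, and every such product occurs. Hence
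\[
|f|\le M+\sum_{q\in\mathcal{Q}}|f_q|,\qquad f_q(\alpha):=f(q^k\alpha;P/q,\pi(q)).
\]
We have $M\le P^{1/k}\le V/2$ and $|\mathcal{Q}|\le MR$. So wherever $|f|\ge V$, there is $q\in\mathcal{Q}$ with $|f_q|\ge V/(2MR)$. The map $\alpha\mapsto q^k\alpha$ preserves measure, so \eqref{Tdef} gives
\begin{equation}\label{rescale}
\meas\{|f_q|\ge V/(2MR)\}\le T\mu\,(2R)^pM^{p/2}.
\end{equation}

\smallskip
\emph{Step 2: common factors.}
For $g\in\A$, the part of $f$ with $g\mid x$ is $h_g(\alpha):=f(g^k\alpha;P/g,R)$. Let $\mathfrak{B}$ be the set where $|h_g|\ge Vg^{-1/4}$ for some $g\in\A$ with $g>G$. By \eqref{Tdef}, and since $p\ge8$ and $P$ is large,
\begin{equation}\label{Bset}
\meas\mathfrak{B}\le T\mu\sum_{g>G}g^{-p/4}\le T\mu/4 .
\end{equation}
For $q\in\mathcal{Q}$, let $F_q$ be the part of $f$ with $(x,q)\le G$. By M\"obius inversion, the part of $f$ with $(x,q)=d$ is a combination of the $h_g$ with $d\mid g\mid q$, with coefficients in $\{0,\pm1\}$. The integer $q$ has $O(P^{\tau/16})$ divisors. So outside $\mathfrak{B}$ we have $|f-F_q|\lsm P^{\tau/8}G^{-1/4}V$, which is at most $V/2$ because $P$ is large. Thus $|F_q|\ge V/2$ at every point outside $\mathfrak{B}$ where $|f|\ge V$.

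\smallskip
\emph{Step 3: the square function.}
Define
\[
\Sigma_q(\alpha):=\sum_{\xi \bmod q^k}\Big|\sum_{\substack{x\in\A\\ x\equiv\xi \bmod q^k}}e(\alpha x^k)\Big|^2=|\A|+\sum_{\substack{x,x'\in\A,\ x\ne x'\\ x\equiv x'\bmod q^k}}e\big(\alpha(x^k-(x')^k)\big).
\]
Let $\mathfrak{E}$ be the set where $\Sigma_q>2P$ for some $q\in\mathcal{Q}$. If $M^k=P$, then $q^k>P$, the last sum is empty, and so is $\mathfrak{E}$. Otherwise $M^k=W^{2p}$. The last sum has at most $2P^2M^{-k}$ terms, so by Lemma \ref{arith}(i) its mean square is $O(P^{2+\tau}W^{-2p})$. Chebyshev's inequality and the bound $M\le W^p$ now give
\begin{equation}\label{Eset}
\meas\mathfrak{E}\lsm MRP^\tau W^{-2p}\le P^{2\tau}W^{-p}\le\mu .
\end{equation}

\smallskip
\emph{Step 4: orthogonality.}
For each $z$, there are $O(G^kP^\tau)$ classes $\xi$ modulo $q^k$ with $\xi^k\equiv z$ and $(\xi,q)\le G$. Indeed, if $(\xi,q)=d$, then Lemma \ref{arith}(ii) puts $\xi/d$ in one of $O(P^\tau)$ classes modulo $(q/d)^k$. Each of these gives $d^{k-1}$ classes $\xi$, and we sum over $d\le G$. By orthogonality and Cauchy--Schwarz,
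\begin{equation}\label{orth}
\begin{split}
q^{-k}\sum_{c\bmod q^k}|F_q(\alpha+cq^{-k})|^2&=\sum_{z\bmod q^k}\Big|\sum_{\substack{x\in\A,\ (x,q)\le G\\ x^k\equiv z\bmod q^k}}e(\alpha x^k)\Big|^2\\
&\lsm P^{(k+1)\tau}\,\Sigma_q(\alpha).
\end{split}
\end{equation}
Let $\mathfrak{U}_q$ be the set where $|f_q|\ge V/(2MR)$ and $\Sigma_q\le2P$. It is invariant under translation by $q^{-k}$. Integrating \eqref{orth} over it gives
\[
\meas\big(\mathfrak{U}_q\cap\{|F_q|\ge V/2\}\big)\lsm P^{(k+1)\tau}W^{-2}\meas\mathfrak{U}_q .
\]

By Steps 1--3, the sets on the left, with $q\in\mathcal{Q}$, cover $\{|f|\ge V\}\setminus(\mathfrak{B}\cup\mathfrak{E})$. By \eqref{rescale}, their total measure is
\[
\lsm T\mu\cdot M^{p/2+1}R^{p+1}P^{(k+1)\tau}W^{-2}.
\]
We have $M^{p/2+1}\le W^{p(p+2)/k}\le W$. So by \eqref{assume}, the factor after $T\mu$ is at most $P^{2k\tau}W^{-1}\le P^{-\vep/(2p)}$. Since $P$ is large, the total measure is at most $T\mu/4$. Adding \eqref{Bset} and \eqref{Eset} gives \eqref{goal}.
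\end{proof}

\section{The reflection inequality}\label{sec:reflect}

Regard a solution of \eqref{system} as an edge, labelled by $y$, that joins the partial sum $w$ over $A$ to the partial sum $z$ over $B$. If many labels meet at a typical $z$, then two edges at $z$ give a solution of $\sigma^A$. If many labels meet at a typical $w$, we get solutions of $\sigma^B$ in the same way. If neither happens, the graph has bounded degree and the variable $y$ contributes nothing to the count. The proof is a weighted form of this trichotomy.

\begin{proof}[Proof of Lemma \ref{reflect}]
Put $n:=|I|+1$. For each $z\in\Z$, let $Y_A(z)$ consist of the $n$ elements $y\in\Y$ for which $r_A(z;y)$ is largest. Ties are broken arbitrarily, and $Y_A(z)=\Y$ if $|\Y|<n$. Define $Y_B(w)$ from $r_B(w;y)$ in the same way. To each solution counted by $\M(\sigma)$ we attach
\[
w:=\sum_{i\in A}c_ix_i^k,\qquad z:=\sum_{i\in B}c_ix_i^k,
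\]
so that $y^k+w+z=0$. We divide the solutions into three classes.

First consider those with $y\in Y_A(z)$ and $y\in Y_B(w)$. Let $\mathcal{E}$ be the set of pairs $(w,z)$ that they produce. A given $z$ lies in at most $n$ of these pairs, since $w=-z-y^k$ for some $y\in Y_A(z)$. Likewise a given $w$ lies in at most $n$ of them. By Cauchy--Schwarz and \eqref{energy}, the size of this class is at most
\begin{align*}
\sum_{(w,z)\in\mathcal{E}}r_A(w)r_B(z)&\le\Big(n\sum_wr_A(w)^2\Big)^{1/2}\Big(n\sum_zr_B(z)^2\Big)^{1/2}\\
&\le n\big(S_{|A|}S_{|B|}\big)^{1/2}.
\end{align*}

Next consider the solutions with $y\notin Y_A(z)$. Put
\[
\ell(z):=\sum_{y\in\Y\setminus Y_A(z)}r_A(z;y).
\]
The size of this class is at most $\sum_z\ell(z)r_B(z)\le\big(S_{|B|}\sum_z\ell(z)^2\big)^{1/2}$. So it suffices to show that
\begin{equation}\label{ell}
\sum_z\ell(z)^2\le\M(\sigma^A).
\end{equation}
Fix $z$. We construct solutions of \eqref{mirror} with both sides equal to $-z$. There are at least $\ell(z)$ choices for $y'$ and $(x_i')_{i\in A}$. Given these, let $X$ be the set of values taken by $y'$ and the $x_i'$. Since $|X|\le n$, the choice of $Y_A(z)$ gives
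\[
\sum_{y\in\Y\setminus X}r_A(z;y)\ge\ell(z).
\]
So there are at least $\ell(z)$ choices for $y$ and $(x_i)_{i\in A}$ such that $y$ differs from $y'$, from every $x_i'$, and from every $x_i$ with $c_i=-1$. Each of the resulting solutions is counted by $\M(\sigma^A)$. Summing over $z$ proves \eqref{ell}.

The remaining solutions have $y\notin Y_B(w)$. By symmetry there are at most $(\M(\sigma^B)S_{|A|})^{1/2}$ of them.
\end{proof}

\section{The iteration}\label{sec:iter}

We now prove Theorem \ref{transfer}. The number of diagonal solutions of \eqref{eqn} is $s!|\A|^s+O(P^{s-1})$, so \eqref{asymp} follows from the bound for $N_s$. We prove that bound by induction on $s$. In this section, an estimate involving $\vep$ is claimed for every $\vep>0$, provided that $R\le P^\eta$ with $\eta$ small enough in terms of $k$ and $\vep$. Only a bounded number of such estimates is used, so one $\eta$ serves for all of them.

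Salberger and Wooley \cite{SW10} proved that if $k\ge(2s-1)^{4s}$, then \eqref{eqn} has $O(P^{s-\delta})$ non-diagonal solutions in integers from $[1,P]$, for some $\delta>0$. Since $k\ge15^{32}$, this covers $s\le8$. So let $s\ge9$. The hypotheses of the theorem remain true for smaller values of $s$. We may therefore assume that, for some $\delta_0\in(0,1/2]$,
\begin{equation}\label{induct}
N_t\lsm P^{t-\delta_0}\qquad(1\le t\le s-1).
\end{equation}
Apply Lemma \ref{reduction} with
\[
M:=P^{\delta_0/k}.
\]
This fixes $q_1,\dots,q_{16}$, the set $\Y$ and a system $\sigma_0$. We may assume that $MR\le P$.

In the systems that follow, each index is either \emph{free}, with $d_i=1$, or has a \emph{colour} $l\in\{1,\dots,16\}$, with $d_i=q_l$. In $\sigma_0$ the index $l\le16$ has colour $l$, and the other $2s-17$ indices are free. Reflection preserves colours, and the new index belonging to $y'$ is free. So if $A$ has $u$ free indices, then $\sigma^A$ has $2u+1$.

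Let $L$ be the least integer with $2^{L-2}\ge s-3$. Then $L\ge5$ and $2^L\le8s$. For $0\le j\le L$ we define a class $\mathcal{S}_j$ of systems.
\begin{itemize}
\item For $0\le j\le4$, exactly $2^{4-j}$ colours occur, each on $2^j$ indices, and at most $2s-17+2j$ indices are free.
\item For $4\le j\le L$, exactly one colour occurs, on $2^j$ indices, and at most $2s-5-2^{j-2}$ indices are free.
\end{itemize}
The two definitions agree at $j=4$, and $\sigma_0\in\mathcal{S}_0$.

\begin{lemma}\label{iter}
If $0\le j\le L$ and $\sigma\in\mathcal{S}_j$, then $\rho(\sigma)\lsm P^{\vep-\delta_0/2^{L+1-j}}$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. Let $u$ be the number of free indices of $\sigma$.

\smallskip
\emph{Case 1: $j\ge4$ and $u\le s-2$.} By the definition of $L$, this includes every $\sigma\in\mathcal{S}_L$. Apply Lemma \ref{congr}, with $A$ the set of free indices and $B$ the set of coloured ones. Here $t=u+1\le s-1$, $|B|=2^j\le8s$ and $q^k>P^{\delta_0}$. By \eqref{sqrt} and \eqref{induct},
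\[
\M(\sigma)^2\lsm P^{|B|+t-\delta_0+\vep}.
\]
Since $|I|+1=|B|+t$, this gives $\rho(\sigma)\lsm P^{\vep-\delta_0/2}$, which is enough.

\smallskip
\emph{Case 2: $4\le j<L$ and $u>s-2$.} Let $A$ consist of $s-2$ free indices, and let $B$ be its complement. Then $|B|\le2^j+s\le5s$, so \eqref{rho} applies. By \eqref{small} and \eqref{induct}, we have $\rho(\sigma^A)\lsm P^{-\delta_0}$. The system $\sigma^B$ has $2^{j+1}$ coloured indices, all of one colour. Its number of free indices is
\[
2(u-s+2)+1\le2(2s-5-2^{j-2})-2s+5=2s-5-2^{j-1}.
\]
So $\sigma^B\in\mathcal{S}_{j+1}$, and the claim follows from \eqref{rho} and the induction hypothesis.

\smallskip
\emph{Case 3: $j<4$.} Let $A$ consist of all the indices of half of the colours, together with $\lceil u/2\rceil$ free indices. Let $B$ be its complement. Both sets have at most $8+s$ elements, so \eqref{rho} applies. Each of $\sigma^A$ and $\sigma^B$ has $2^{3-j}$ colours, each on $2^{j+1}$ indices, and at most $2\lceil u/2\rceil+1\le u+2$ free indices. So both lie in $\mathcal{S}_{j+1}$, and the claim again follows from \eqref{rho}.
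\end{proof}

\begin{rem}
The first four reflections are needed because the map $u\mapsto2u-2s+5$ of Case 2 decreases $u$ only when $u<2s-5$. A single localized variable would leave $u=2s-2$. With sixteen colours we get below this threshold whichever side each reflection selects.
\end{rem}

The system $\sigma_0$ has $2s-1$ indices, and $2^{L+1}\le16s$. So Lemma \ref{iter} gives $\M(\sigma_0)\lsm P^{s-\delta_0/(16s)+\vep}$. We insert this, \eqref{sqrt} and \eqref{induct} into Lemma \ref{reduction}, and obtain
\[
N_s\lsm P^{s-\delta_0}+P^{s-\frac12+\frac{\delta_0}{2k}+\vep}+P^{s+\frac{16\delta_0}{k}-\frac{\delta_0}{16s}+\vep}.
\]
Since $k\ge512s$, we have $16/k\le1/(32s)$. Choosing $\vep$ small enough, we conclude that $N_s\lsm P^{s-\delta}$ with $\delta=\delta_0/(33s)$. This closes the induction. Theorem \ref{transfer} follows, and with it Theorem \ref{main} and Corollary \ref{count}.

\end{document}
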